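\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\theoremstyle{remark}
\newtheorem{question}[subsection]{Question}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\fp}{{\mathfrak p}}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Symbols in top degree]{Symbols in the top Galois cohomology of function fields over number fields}
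\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a function field in $n$ variables over a number field. Suppose that $K$ is not formally real and contains a root of unity of prime order $\ell$. We show that every class in the top cohomology group $H^{n+2}(K,\ZZ/\ell)$ is a symbol, and that any finite set of classes has $n+1$ common slots. The first statement was known for $n\leq 1$, by work of Tate and Suresh.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Let $\ell$ be a prime, and let $F$ be a field containing a primitive $\ell$th root of unity. Every $a\in F^*$ has a Kummer class $(a)\in H^1(F,\ZZ/\ell)$. A cup product $(a_1,\dots,a_q)$ of such classes is called a \emph{symbol}, and the $a_i$ are its \emph{slots}. By the norm residue theorem \cite{Vo} every cohomology class is a sum of symbols, but the theorem does not bound the number of terms. One term is enough in $H^2$ of a number field, and there any finite set of classes even has a common slot \cite{Ta,Le}.

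Now let $K$ be finitely generated of transcendence degree $n$ over $\QQ$ and not formally real. Then $K$ has cohomological dimension $n+2$, and one can ask whether $H^{n+2}(K,\ZZ/\ell)$ behaves in the same way. Suresh \cite{Su} proved that it consists of symbols for curves over totally imaginary number fields. Earlier, Parimala and Suresh \cite{PS} had treated surfaces over finite fields. Common slots in top degree were studied for other fields of this kind by Becher and Gupta \cite{BG} and by Dijols, Parimala, Sujatha and Ure \cite{DPSU}. These arguments take place on regular two-dimensional schemes. For general $n$, regular models are not known to exist, and the Hasse principle of Kerz and Saito \cite{KS} does not cover the primes above $\ell$.

\subsection{}
We answer the question for every $n$. Our main result (Theorem \ref{main}) says that if $K$ contains the $\ell$th roots of unity, then any $\alpha_1,\dots,\alpha_r\in H^{n+2}(K,\ZZ/\ell)$ can be written as
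$$
\alpha_t=(g_t,f_1,\dots,f_{n+1}),\qquad t=1,\dots,r.
$$
To our knowledge this is new for every $n\geq2$, even when $r=1$.

The proof starts from Jannsen's Hasse principle \cite{Ja}. We supplement it with two Hasse principles that allow $\ell$ to be the residue characteristic (Theorems \ref{finite} and \ref{local}). We then construct a singular model of $K$ over $\ZZ$ with $n+1$ boundary divisors, on which each $\alpha_t$ is described by finitely many characters of finite fields. The $g_t$ interpolate these characters. The $f_i$ are equations of the boundary divisors, chosen by class field theory on curves.

\subsection{Notations}
Valuations may have any rank. For a valuation $w$ of $F$ we write $\cO_w$, $\kappa(w)$ and $F_w$ for its ring, its residue field and the \emph{henselization} of $F$. As usual, $\ZZ/\ell^s(j)$ means $\mu_{\ell^s}^{\otimes j}$, or $W_s\Omega^j_{\log}[-j]$ in characteristic $\ell$. The norm residue theorem \cite{Vo,BK} identifies $H^j(F,\ZZ/\ell^s(j))$ with $K^M_j(F)/\ell^s$, and so gives an injection
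\begin{equation}\label{inj}
H^{j+1}(F,\ZZ/\ell(j))\hookrightarrow H^{j+1}(F,\QQ_\ell/\ZZ_\ell(j)).
\end{equation}
A bar over a variety denotes base change to an algebraic closure. The dimension of a point is the Krull dimension of its closure, and a set of negative dimension is empty.

\section{A Hasse principle over finite fields}

\subsection{}\label{facts}
In this section we work over a finite field of characteristic $p$, and $\ell=p$ is allowed. We follow the Lefschetz method of Jannsen, Saito and Kerz \cite{KS}, but with a Galois alteration in place of one of degree prime to $\ell$.

Put $\Lambda=\QQ_\ell/\ZZ_\ell$. For a smooth affine variety $V$ of dimension $m$, or for its function field, put $T(V)=H^{m+1}(V,\Lambda(m))$. We use the following facts \cite{Ka,JSS}, \cite[\S1]{KS}.
\begin{enumerate}
\item[(a)] The group $T(V)$ is divisible. Its Pontryagin dual is the group of Frobenius invariants in $H^m_c(\overline V,\ZZ_\ell)$.
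\item[(b)] For a smooth divisor $V_1\subset V$, the residue map gives an exact sequence $T(V)\to T(V\setminus V_1)\to T(V_1)\to0$.
\item[(c)] A \emph{chain} on a function field $\kappa$ in $e$ variables is a composite $\omega$ of $e$ divisorial valuations. The iterated residue $\partial_\omega\colon T(\kappa)\to H^1(\kappa(\omega),\Lambda)=\Lambda$ vanishes on classes that die in $\kappa_\omega$. For a finite extension of $\kappa$ one has $\partial_\omega\circ\Cor=\sum_{\omega'|\omega}\partial_{\omega'}$.
\end{enumerate}

\begin{lemma}\label{lefschetz}
Let $Y$ be smooth and projective of dimension $m\geq2$, with a finite morphism to a projective space. If $H\subset Y$ is the preimage of a general hyperplane, defined over a finite extension of the ground field, then $T(Y\setminus H)=0$.
\end{lemma}

\begin{proof}
By \ref{facts}(a) it suffices to show that no eigenvalue of Frobenius on $H^m(\overline Y,\QQ_\ell)$ or $H^{m-1}(\overline H,\QQ_\ell)$ is a root of unity. For a smooth projective variety this holds in all positive degrees, by \cite{De}, and by \cite{KM} when $\ell=p$.

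The divisor $H$ may be singular. Take a proper hypercovering $H_\bullet\to H$ by smooth projective varieties \cite{dJ1}. By the descent spectral sequence, the number of root of unity eigenvalues on $H^j(\overline H,\QQ_\ell)$ is the $j$th Betti number of the simplicial set $\pi_0(\overline H_\bullet)$. It does not depend on $\ell$, so we may assume $\ell\neq p$. The total space of the family of all $H$ is a projective bundle over $Y$, hence smooth. The derived direct image of $\QQ_\ell$ on the space of hyperplanes is therefore pure. On the open set where its cohomology sheaves are lisse, $H^j(\overline H,\QQ_\ell)$ is pure of weight $j$ \cite[6.2.5, 6.2.6]{De}. Since $m-1>0$, we are done.
\end{proof}

\begin{theorem}\label{finite}
Let $\kappa$ be finitely generated of transcendence degree $e$ over $\FF_p$. If $\alpha\in H^{e+1}(\kappa,\ZZ/\ell(e))$ vanishes over $\kappa_\omega$ for every valuation $\omega$ with finite residue field, then $\alpha=0$.
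\end{theorem}

\begin{proof}
We may assume $e\geq1$. By \eqref{inj} we may regard $\alpha$ as an element of $T(\kappa)$, and we extend it to a smooth affine model $U$. By de Jong's theorem \cite[\S5]{dJ2}, there is a smooth projective variety $X$ with an action of a finite group $G$ and the following properties. Its function field $\kappa'$ is finite over $\kappa$, and $(\kappa')^G$ is purely inseparable over $\kappa$. It has a normal crossing divisor $D=D_1+\dots+D_c$, with each $D_i$ smooth and $G$-stable, whose complement maps to $U$. Since $T(U)$ is divisible, we can divide $\alpha$ by $[\kappa':\kappa]$ and pull back. This gives a class $\alpha'$ on $X\setminus D$ with $\Cor\alpha'=\alpha$ in $T(\kappa)$.

The \emph{strata} are the components of the intersections of the $D_i$, including $X$ itself. Let $H$ be the preimage of a general hyperplane section of $X/G$. It exists after a constant field extension of large prime degree different from $\ell$, which affects neither the hypothesis nor the conclusion. Write $Y^\circ=Y\setminus H$. By Lemma \ref{lefschetz}, $T(Y^\circ)=0$ for all strata $Y$ of dimension at least two. Let $\mathcal P$ and $\mathcal C$ be the sets of strata of dimensions zero and one, and let $\mathcal Q$ be the set of points where the curves in $\mathcal C$ meet $H$.

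We claim that the residue map $T(X^\circ\setminus D)\to\Lambda^{\mathcal P}$ is onto, and that the residues along curves identify its kernel $N$ with $\bigoplus_{C\in\mathcal C}T(C^\circ)$. We prove this by induction on $c$, for all smooth affine pairs whose strata of dimension at least two have $T=0$. The case $c=0$ is trivial. With $D'=D-D_c$ we have the exact sequence
$$
T(X^\circ\setminus D')\to T(X^\circ\setminus D)\to T(D_c^\circ\setminus D')\to0 .
$$
The set of strata of the middle pair is the disjoint union of those of the outer pairs, and classes coming from the left have no residues along strata contained in $D_c$. Hence the claim for the outer pairs gives it for the middle one.

Class field theory for the curves $C$ now yields an exact sequence of $G$-modules
$$
0\to N\to\Lambda^{\mathcal Q}\to\Lambda^{\mathcal C}\to0 .
$$
Since $\Lambda$ is divisible, Shapiro's lemma gives $H_1(G,\Lambda^{\mathcal C})=0$. So the map of coinvariants $N_G\to(\Lambda^{\mathcal Q})_G$ is injective.

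The ordering of the $D_i$ attaches a chain on $\kappa'$ to each point of $\mathcal P\cup\mathcal Q$, in a $G$-equivariant way. The group $G$ is transitive on the chains above a given chain of $\kappa$. By \ref{facts}(c), any class with corestriction $\alpha$ therefore has residues that sum to zero on each $G$-orbit. So $\alpha'$ maps to zero in $(\Lambda^{\mathcal P})_G$, and after subtracting classes of the form $(g-1)\gamma$ we may assume $\alpha'\in N$. Then $\alpha'$ maps to zero in $(\Lambda^{\mathcal Q})_G$, hence in $N_G$. Thus $\Cor\alpha'=0$.
\end{proof}

\section{A Hasse principle over $p$-adic fields}

\subsection{}
In this section $k$ is a finite extension of $\QQ_p$, with absolute Galois group $G$ and inertia group $I$, and $K/k$ is finitely generated of transcendence degree $n$. We use a Mayer--Vietoris argument, as Harbater, Hartmann and Krashen do for curves \cite{HHK}. It requires an approximation lemma in degree $n+1$. We deduce that lemma from the vanishing of cocycles that are trivial on procyclic subgroups, a device used over global fields in \cite{Se,Ja}.

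Call a $p$-adic representation $W$ of $G$ \emph{effective} if it is de Rham and $\mathrm{Fil}^0D_{\rm dR}(W)=D_{\rm dR}(W)$. Let $W^0$ be the largest subrepresentation on which $I$ has finite image. The functor $W\mapsto W^0$ is exact on effective representations. Indeed, $W$ is potentially semistable \cite{Be}. Weak admissibility implies that all slopes of its filtered module are nonnegative, and that the part of slope zero is a weakly admissible submodule with Hodge weights zero. By \cite{CF} and \cite{Sen} this submodule corresponds to $W^0$, and taking the part of slope zero is exact.

\begin{lemma}\label{cocycle}
Let $W$ be effective, and let $\xi\colon G\to W$ be a continuous cocycle such that $\xi(g)\in(g-1)W$ for all $g$. Then $\xi$ is a coboundary.
\end{lemma}

\begin{proof}
We may replace $G$ by an open subgroup. So assume that $I$ acts trivially on $W^0$, and that the Zariski closures $\mathbf G$ and $\mathbf I$ of $G$ and $I$ in $\mathrm{GL}(W)$ are connected. Put $W'=W/W^0$, so that $(W')^0=0$.

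Let $E$ be the extension of $\QQ_p$ by $W'$ defined by $\xi$, and let $\mathbf H$ be the Zariski closure of $G$ in $\mathrm{GL}(W\oplus E)$. The kernel $N$ of $\mathbf H\to\mathbf G$ is a subrepresentation of $W'$. The cocycle vanishes on elements acting trivially on $W$. Hence the Lie algebra $\mathfrak h$ of the image of $G$ in $\mathrm{GL}(W\oplus E)$ injects into $\mathrm{End}(W)$. The derived algebra of $\mathrm{Lie}\,\mathbf H$ equals $[\mathfrak h,\mathfrak h]$ \cite[7.9]{Bo}, so it meets $N$ trivially. Thus $\mathfrak h$ acts trivially on $N$, and $N\subset(W')^0=0$. It follows that $E$ is an algebraic representation of $\mathbf G$. So $E$ is de Rham, hence effective, and $E^0$ splits the extension. We may therefore assume that $\xi$ takes values in $W^0$.

Call $g$ \emph{good} if $g-1$ is invertible on $W'$. We claim that good elements are dense in each coset $g_0I$. An irreducible subquotient of $W'$ has nonnegative Hodge weights, not all zero, so its determinant is nontrivial on $\mathbf I$. The same holds for its irreducible factors $V$ over $\overline\QQ_p$, since they are conjugate. The image of $\mathbf I$ in $\mathrm{GL}(V)$ is normal in the connected reductive image of $\mathbf G$. Its central torus therefore acts by scalars, and it is nontrivial. So $\det(g-1|V)$ is not identically zero on $g_0\mathbf I$. Every nonempty open subset of $g_0I$ is Zariski dense in $g_0\mathbf I$, and the claim follows.

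For good $g$ we have $\xi(g)\in(g-1)W\cap W^0=(g-1)W^0$. Applied to $g\in I$, this shows that $\xi$ vanishes on $I$. Applied to a good lift of Frobenius, it then shows that $\xi$ is a coboundary.
\end{proof}

\begin{lemma}\label{constant}
The group $H^{n+1}(K,\QQ_p/\ZZ_p(n+1))$ is generated by the images of the classes
\begin{equation}\label{dec}
\Cor_{k'/k}\bigl((a)\cup m\bigr),\qquad a\in k'^*,\quad m\in H^n(K\otimes_kk',\ZZ/p^s(n)),
\end{equation}
where $s\geq1$ and $k'/k$ is finite.
\end{lemma}

\begin{proof}
The group equals $K^M_{n+1}(K)\otimes\QQ_p/\ZZ_p$. So for each symbol $\beta$ it suffices to find $N\geq1$ such that, for all $s$, the class of $N\beta$ modulo $p^s$ is a sum of classes \eqref{dec}. Choose a smooth affine model $U$ on which the slots of $\beta$ are units. Put $L=H^n(\overline U,\ZZ_p(n))$ and $L_s=L/p^s=H^n(\overline U,\ZZ/p^s(n))$. There is an exact sequence
$$
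H^2\bigl(k,H^{n-1}(\overline U,\ZZ/p^s(n+1))\bigr)\to H^{n+1}(U,\ZZ/p^s(n+1))\to H^1(k,L_s(1)).
$$
Since $k$ has cohomological dimension two, every class on the left is a corestriction from an arbitrarily large $k'$. Over a large $k'$ it is a sum of products of symbols of $k'$ with classes in $H^{n-1}(U_{k'})$. So the left term contributes only sums of classes \eqref{dec}.

Let $J_s\subset H^1(k,L_s(1))$ be generated by the classes \eqref{dec} with $m$ defined on $U_{k'}$. Let $\xi$ be a cocycle with values in $L_s^\vee$ that annihilates $J_s$ under local duality. Then $\langle m,\xi(g)\rangle=0$ for all such $m$ and all $g$ fixing $k'$. The fixed field of any $g\in G$ has cohomological dimension at most one. Hence every $g$-invariant element of $L_s$ is the image of such an $m$, for some $k'$ fixed by $g$. We conclude that $\xi(g)\in(g-1)L_s^\vee$ for all $g$.

Let $H^1_*\subset H^1(k,L^\vee)$ consist of the classes with $\xi(g)\in(g-1)L^\vee$ for all $g$. This group is finite. Otherwise it would contain a copy of $\QQ_p/\ZZ_p$, which is the image of a line $\QQ_p\xi\subset H^1(k,W)$ with $W=\mathrm{Hom}(L,\QQ_p)$. If $c\geq1$ kills the torsion of $L$, then
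$$
c\,\xi(g)\in(g-1)W+p^s\,\mathrm{Hom}(L,\ZZ_p)\quad\text{for all }s,
$$
so $\xi(g)\in(g-1)W$. But $W$ is effective, because $H^n(\overline U,\QQ_p)$ is de Rham with Hodge weights in $[0,n]$ \cite{Ki}. This contradicts Lemma \ref{cocycle}.

Let $N$ be the order of $H^1_*$. The classes of $\beta$ come from one element of $H^1(k,L(1))$, which is dual to $H^1(k,L^\vee)$. So $N\beta$ is orthogonal to the annihilator of $J_s$, and its class lies in $J_s$.
\end{proof}

For a ring $R$ with $\cO_k\subset R\subset K$, let $R^h$ be its henselization along $pR$, and put
$$
\mathcal H^q(R)=H^q\bigl(R^h\otimes_RK,\QQ_p/\ZZ_p(n+1)\bigr).
$$
This commutes with filtered unions of rings, and $\mathcal H^q(\cO_k)$ is the cohomology of $K$.

\begin{lemma}\label{approx}
The map $\mathcal H^{n+1}(\cO_k)\to\mathcal H^{n+1}(R)$ is onto.
\end{lemma}

\begin{proof}
A given class comes from $R_1\otimes_RK$, for an \'etale $R$-algebra $R_1$ with a map to $R^h$. By Lemma \ref{constant} we may assume that it has the form \eqref{dec} there, with $a\in\cO_{k'}$. Let $F$ be the fraction field of $R$. Put $F_1=(R_1\otimes_RF)\otimes_kk'$, and let $B$ be the integral closure of $R$ in $F_1$.

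The map $R_1\to R^h$ makes $(R^h\otimes_RF)\otimes_kk'$ a direct factor of $F_1\otimes_RR^h$. Its idempotent $\epsilon$ lies in $B^h=B\otimes_RR^h$, since integral closure commutes with \'etale base change. Choose $u\in B$ congruent to $\epsilon a+1-\epsilon$ modulo a high power of $p$. The ring $B^h$ is henselian along $p$, so these two elements differ by the $p^s$th power of a unit. If $u$ vanishes on a factor of $F_1$, then the corresponding factor of $B^h[1/p]$ is zero, and we replace $u$ by $1$ there. The corestriction of $(u)\cup m$ from $F_1\otimes_FK$ to $K$ now restricts to the given class.
\end{proof}

\begin{theorem}\label{local}
Let $\ell$ be any prime. If $\alpha\in H^{n+2}(K,\ZZ/\ell(n+1))$ vanishes over $K_w$ for every valuation $w$ of residue characteristic $p$, then $\alpha=0$.
\end{theorem}

\begin{proof}
For $\ell\neq p$ this follows from \cite{KS}. Indeed, after an extension of degree prime to $\ell$, the field $K$ has a regular projective model over $\cO_k$ \cite[Exp.~X]{ILO}. The residues of $\alpha$ along vertical divisors vanish by hypothesis. Those along horizontal divisors vanish by induction on $n$, using composite valuations. By \cite[Theorem 0.4]{KS}, a class without residues is zero.

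Let $\ell=p$. Suppose that $R$ is finitely generated over $\cO_k$, and let $t\in K^*$. Let $j\colon\Spec K\to Y\subset\PP^1_R$ be the map given by $t$, where $Y$ is the closure of the image. Then $Y$ is covered by $\Spec R[t]$ and $\Spec R[t^{-1}]$. By proper base change and its affine analog \cite{Ga1}, the groups $\mathcal H^q$ of $R$, $R[t]$, $R[t^{-1}]$ and $R[t,t^{-1}]$ are the cohomology groups of $Rj_*\QQ_p/\ZZ_p(n+1)$ on $Y\otimes\FF_p$, on its two charts, and on their intersection. By Lemma \ref{approx}, the connecting map into degree $n+2$ in the Mayer--Vietoris sequence is zero. Hence
\begin{equation}\label{mv}
\mathcal H^{n+2}(R)\to\mathcal H^{n+2}(R[t])\oplus\mathcal H^{n+2}(R[t^{-1}])
\end{equation}
is injective. Passing to the limit, we get this for every $R$.

Suppose $\alpha\neq0$. By \eqref{inj} and Zorn's lemma, there is a maximal $R$ such that $\alpha$ is nonzero in $\mathcal H^{n+2}(R)$. By \eqref{mv} it is a valuation ring, and $p$ is not a unit because $R^h\neq0$. Let $\fp$ be the radical of $pR$, and let $w$ be the valuation with ring $R_\fp$. Since $\fp R_\fp=\fp$, the ideal $\fp R^h$ is also an ideal of $R^h\otimes_RR_\fp$. Whether a pair is henselian depends only on the ideal \cite{Ga2}, so this ring is henselian along $\fp$. Therefore $K_w$ maps to $R^h\otimes_RK$, and $\alpha$ is nonzero over $K_w$, a contradiction.
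\end{proof}

\section{A model with colored boundary}

\subsection{}\label{setup}
From now on $K$ is finitely generated of transcendence degree $n$ over $\QQ$, is not formally real, and contains a primitive $\ell$th root of unity $\zeta$. We use $\zeta$ to drop Tate twists in characteristic zero, and write $H^q(K)$ for $H^q(K,\ZZ/\ell)$. Put $d=n+1$. Let $k$ be the algebraic closure of $\QQ$ in $K$, and let $\fo$ be its ring of integers.

Jannsen \cite[Theorem 0.1, Proposition 1.2]{Ja} proved that a class in $H^{d+1}(K)$ is zero if it dies after extension of constants to each completion of $k$. He also showed that any class dies over $K\otimes_kk_v$ for almost all finite places $v$. The archimedean places impose no condition here, because the corresponding function fields are not formally real and so have cohomological dimension $n$. Theorem \ref{local} therefore gives the following.

\begin{corollary}\label{global}
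A class in $H^{d+1}(K)$ that vanishes over $K_w$ for all valuations $w$ of positive residue characteristic is zero. \qed
\end{corollary}

\subsection{}
Let $\alpha\in H^{d+1}(K)$, and let $v$ be a finite place of $k$. The maximal unramified extension $k_v^{\rm ur}$ has cohomological dimension one, so $K\otimes_kk_v^{\rm ur}$ has cohomological dimension at most $d$. Hence $H^{d+1}(K\otimes_kk_v)$ is the group of Frobenius coinvariants of $H^d(K\otimes_kk^{\rm ur}_v)$. By the norm residue theorem we can thus write
\begin{equation}\label{rep}
\alpha=\Cor_{k'/k_v}(\chi\cup\beta)\quad\text{over }K\otimes_kk_v.
\end{equation}
Here $k'/k_v$ is finite and unramified, with ring of integers $\fo'$. The class $\chi\in H^1(k')$ is an unramified character, and $\beta$ is a formal sum of symbols of length $d$ over $K\otimes_kk'$.

Fix classes $\alpha_1,\dots,\alpha_r$. For each of them and each $v$, fix an expression \eqref{rep}, with $\beta=0$ for almost all $v$. By a \emph{model} we mean an integral projective $\fo$-scheme with function field $K$.

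The model below is a tropical compactification; compare \cite{Ha,LQ}. Its ambient toric variety is a maximal wonderful blowup in the sense of \cite{MP}, which allows us to sort the boundary into $d$ divisors. Such colorings were used to split ramification in \cite{Pi,AAIKL}.

\begin{proposition}\label{model}
There is a model $\cX$ with effective Cartier divisors $D_1,\dots,D_d$ such that:
\begin{enumerate}
\item the generic fiber is smooth, and on it the $D_i$ are smooth and cross normally;
\item $\dim\bigcap_{i\in I}D_i\leq d-|I|$ for all $I\subset\{1,\dots,d\}$;
\item at every point of $\cX\otimes\fo'$, each slot of each $\beta$ is a unit times a Laurent monomial in local equations of the $D_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the inverse limit of $\cX\otimes\fo'$ over all models. It is quasi-compact, and its local rings are localizations of rings $\cO_w\otimes_\fo\fo'$. These are ind-\'etale over $\cO_w$, so they are valuation rings with the same value group. Thus each slot is locally a unit times an element of $K^*$. By compactness there are a model $\cX_0$ and a finite set $A_0\subset K^*$ such that, at every point of $\cX_0\otimes\fo'$, each slot is a unit times an element of $A_0$. We choose one such pair for all the $\beta$.

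Take a projective resolution $X$ of the generic fiber of $\cX_0$, a simple normal crossing divisor $B\subset X$, and units $a_1,\dots,a_N$ on $U=X\setminus B$. We require that the $a_i$ include the following: the set $A_0$; the ratios of homogeneous coordinates for projective embeddings of $\cX_0$ and of $X$; and a local equation of each component of $B$ at each of its points. To achieve this, first deal with $A_0$ and $\cX_0$. Then choose $M$ such that $M$ and all $M(B')$ are very ample, where $B'$ runs over the components of $B$. Add to $B$ the divisors of a general basis of sections of each of these bundles. The required functions are then ratios of sections.

The $a_i$ embed $U$ in $\mathbb G_m^N$. For $x\in X$, the vectors $(\ord_{B'}a_i)_i$ with $x\in B'$ are part of a basis of $\ZZ^N$. They span a cone $\sigma_x$. Next, pull back to a regular projective alteration of $\cX_0$ on which the divisors of the $a_i$ have simple normal crossings \cite[8.2]{dJ1}. This shows that there are finitely many rational subspaces $V\subset\RR^N$ of dimension at most $d$ such that, for each valuation $w$ of $K$, the vector $(w(a_i))_i$ satisfies the equations of one of them.

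Choose a smooth projective fan $\Sigma_0$ in which each $V$ and each $\sigma_x$ is a union of cones. We take it so fine that the two systems of homogeneous coordinates define morphisms on its toric scheme. Let $\Sigma$ be its barycentric subdivision, and let $\cX$ be the closure of $U$ in the toric $\fo$-scheme $P_\Sigma$. Then $\cX$ dominates $\cX_0$, and its generic fiber dominates $X$. Let $D_i$ be the restriction to $\cX$ of the sum of the toric divisors attached to barycenters of $i$-dimensional cones of $\Sigma_0$. For fixed $i$ these toric divisors are disjoint.

Suppose that $\cX$ meets the orbit $O_\sigma$, and take a valuation centered at a point of the intersection. Its vector satisfies the linear conditions defining the relative interior of $\sigma$, and those defining some $V$. These conditions then have a real solution, so $\sigma\subset V$. Hence $\sigma$ lies in a cone of $\Sigma_0$ of dimension at most $d$. So $D_i$ is empty for $i>d$, and (3) follows.

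Near $x\in X$, the map $U\to\mathbb G_m^N$ is a monomial map in the equations of $B$, multiplied by units. So the generic fiber of $\cX$ is locally the toric modification of $X$ given by the smooth subdivision that $\Sigma$ induces on $\sigma_x$. This proves (1), and also (2) for horizontal components.

Finally, let $Z$ be an irreducible closed subset of a closed fiber of $\cX\cap O_\sigma$. It is affine. So if $\dim Z>0$, its boundary in $\cX$ has dimension $\dim Z-1$, and lies in orbits of larger cones. Repeating this, we find that $\cX$ meets the orbit of a cone of dimension at least $\dim\sigma+\dim Z$. Hence $\dim Z\leq d-\dim\sigma$, which proves (2).
\end{proof}

\subsection{}\label{lift}
Let $F$ be a henselian valued field with residue field $\kappa$ of characteristic $p>0$, and let $\chi\in H^1(\kappa,\ZZ/\ell)$, viewed as an unramified character of $F$. By Hensel's lemma, $\chi\cup(u)=0$ for every unit $u$ whose residue is a norm from the extension defined by $\chi$. If $\kappa$ is finite, this holds for all units.

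When $F\supset k$ there are homomorphisms
$$
\lambda\colon H^{e+1}(\kappa,\ZZ/\ell(e))\to H^{e+1}(F),\qquad \chi\cup(\bar u_1,\dots,\bar u_e)\mapsto\chi\cup(u_1,\dots,u_e).
$$
For $\ell\neq p$ this is inflation. For $\ell=p$ the source is the quotient of $\kappa\otimes(\kappa^*)^{\otimes e}$ by the tensors $(a^p-a)\otimes\cdots$, the tensors $a\otimes a\otimes\cdots$, and those with a repeated entry from $\kappa^*$ (see \cite[\S4]{BK}). The formula respects these relations, since $a$ and $-1$ are norms from the Artin--Schreier extension defined by $a$. The map $\lambda$ commutes with corestriction along unramified extensions. For $\ell=p$ this follows from the projection formula, because $\Omega^e_{\kappa'}=\kappa'\otimes_\kappa\Omega^e_\kappa$ when $\kappa'/\kappa$ is finite and separable.

\subsection{}
We now describe one of our classes $\alpha$ on $\cX$. Let $\xi\in\cX$ lie above a finite place $v$. Put $I=\{i:\xi\in D_i\}$ and $e=d-|I|$, so that $\dim\xi\leq e$. Let $x_i$ be local equations of the $D_i$, and let $x_J$ denote the symbol $(x_j)_{j\in J}$ in increasing order.

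Since $\chi\cup(-1)=0$, the product $\chi\cup\beta$ in \eqref{rep} is alternating in the slots of $\beta$. At each point $\xi'$ of $\cX\otimes\fo'$ above $\xi$ we can therefore expand $\beta$ in the exterior algebra:
$$
\beta=\sum_{J\subset I}\beta_J\wedge x_J,\qquad\beta_J\in\textstyle\bigwedge^{d-|J|}\cO_{\xi'}^*.
$$
The coefficient $\beta_I$ does not depend on the choice of the $x_i$. Define
$$
A_\xi=\sum_{\xi'}\Cor_{\kappa(\xi')/\kappa(\xi)}(\chi\cup\bar\beta_I)\in H^{e+1}(\kappa(\xi),\ZZ/\ell(e)).
$$
Let $S$ be the finite set $D_1\cap\dots\cap D_d$. For $P\in S$ the class $A_P$ is a character of the finite field $\kappa(P)$, which we denote by $\psi_P$. Define signs $\varepsilon_I$ by $x_1\wedge\dots\wedge x_d=\varepsilon_I\,x_{I^c}\wedge x_I$.

\begin{lemma}\label{formula}
{\rm(a)} If $w$ is a valuation of $K$ centered at $\xi$, then $\alpha=\lambda(A_\xi)\cup x_I$ over $K_w$. If $\dim\xi<e$, then $A_\xi=0$.

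{\rm(b)} Let $\omega$ be a valuation of $\kappa(\xi)$ with finite residue field and center $P$. Over $\kappa(\xi)_\omega$ we have $A_\xi=0$ if $P\notin S$, and $A_\xi=\varepsilon_I\,\psi_P\cup x_{I^c}$ if $P\in S$. Here the $x_i$ are local equations at $P$.
\end{lemma}

\begin{proof}
The group $H^{j+1}(\kappa(\xi'),\ZZ/\ell(j))$ vanishes for $j>\dim\xi$. So the terms with $J\neq I$ die over $K_w$, and \ref{lift} gives (a). For (b), compute $\beta_I$ from the expansion of $\beta$ at the points above $P$. By \ref{lift}, every term containing a unit at such a point dies when multiplied by $\chi$. Only the term with $J=\{1,\dots,d\}$ remains, and it occurs only if $P\in S$.
\end{proof}

\begin{lemma}\label{recip}
Let $C$ be a one-dimensional component of $\bigcap_{j\neq i}D_j$. Then
$$
\sum_Q\ord_Q(x_i)\,\psi_P(\mathrm{Frob}_Q)=0,
$$
where $Q$ runs over the places of the global field $\kappa(C)$ whose center $P$ lies in $S$, and $x_i$ is a local equation of $D_i$ at $P$.
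\end{lemma}

\begin{proof}
Let $\xi$ be the generic point of $C$. If $C$ is vertical, this is the reciprocity law for the Brauer class $A_\xi$, by Lemma \ref{formula}(b).

Otherwise $\xi$ is a smooth closed point of the generic fiber. Since $K$ is not formally real, $\kappa(\xi)$ has no real places. The $x_j$ with $j\neq i$ are regular parameters at $\xi$, and define a discrete valuation of rank $n$ with residue field $\kappa(\xi)$. Let $A\in H^2(\kappa(\xi))$ be the iterated residue of $\alpha$. Compose this valuation with a finite place $Q$ centered at $P$, apply Lemma \ref{formula}(a), and take residues. Over $\kappa(\xi)_Q$ we find that $A=\pm\psi_P\cup(x_i)$ if $P\in S$, with a fixed sign, and that $A=0$ otherwise. Now apply reciprocity to $A$.
\end{proof}

\section{Common slots}

\subsection{}
Let $\psi_{t,P}$ be the characters attached to $\alpha_t$. We first interpolate them, as in \cite{Su}. Put $\pi=\zeta-1$. Wherever a function $a$ is regular and $1+\pi^\ell a$ is invertible, the equation
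$$
\bigl((1+\pi y)^\ell-1\bigr)/\pi^\ell=a
$$
defines an \'etale $\ZZ/\ell$-torsor. In characteristic $\ell$ it is the torsor $y^\ell-y=a$, and elsewhere it is the Kummer torsor of $1+\pi^\ell a$.

Choose a finite set $S'\supset S$ of closed points that meets every component of every $\bigcap_{i\in I}D_i$, including $\cX$ itself. By prescribing the values of $a$ on $S'$, we obtain $g_1,\dots,g_r\in K^*$ such that each $(g_t)$ extends to a torsor $\chi_t$ on a neighborhood of $S'$, with fiber $\psi_{t,P}$ at every $P\in S$. Choose an ample line bundle $\cL$ and a section $h$ that vanishes outside these neighborhoods and nowhere on $S'$. Let $H$ be its zero set. We call a closed point of $\cX\setminus H$ \emph{split} if all the $\chi_t$ are trivial there.

\begin{lemma}\label{modulus}
There is an integer $N\geq1$ with the following property. Let $\Spec F\to\cX\setminus H$ be a point with values in a field, and let $w$ be a henselian valuation of $F$ centered on $H$. If $w(y)\geq Nw(h)$, then $\chi_t\cup(1+y)=0$ over $F$ for all $t$.
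\end{lemma}

\begin{proof}
Cover $\cX$ by finitely many affine open sets $V$ trivializing $\cL$. Over $V\setminus H$ the algebra of $\chi_t$ has an element $\theta$ of trace one. Then
$$
\mathrm{Norm}(1+yz\theta)=1+y\Bigl(z+\sum_{i\geq2}y^{i-1}s_iz^i\Bigr),\qquad s_i\in\cO(V)[h^{-1}].
$$
Take $N$ such that all $h^{N-1}s_i$ are regular. The coefficients $y^{i-1}s_i$ then have positive valuation, and by Hensel's lemma the expression in parentheses equals $1$ for some $z\in F$. So $1+y$ is a norm.
\end{proof}

\begin{proposition}\label{slots}
There are $f_1,\dots,f_d\in K^*$ and closed sets $E_1,\dots,E_d\subset\cX$ such that, with $F_0=H$ and $F_i=D_i\cup E_i$:
\begin{enumerate}
\item $\dim\bigcap_{j\in J}F_j\leq d-|J|$ for all $J\subset\{0,\dots,d\}$;
\item no $E_i$ meets $S$, and all points of $F_1\cap\dots\cap F_d$ outside $S$ are split;
\item outside $E_i$ the function $f_i$ is a local equation of $D_i$, and $f_i\equiv1\bmod h^N$ at the points of $H\setminus F_i$.
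\end{enumerate}
\end{proposition}

\begin{proof}
Conditions (1) and (2) hold when all $E_i$ are empty. We construct the pairs $(f_i,E_i)$ one at a time, preserving these two conditions. Each $E_i$ will be the support of a Cartier divisor.

At the $i$th step let $\Gamma$ be the reduced intersection of the $F_j$ with $1\leq j\leq d$ and $j\neq i$. It is empty or of pure dimension one, and it meets $D_i$ and $H$ in disjoint finite sets. Let $Z\subset\Gamma$ consist of these two sets and the singular points of $\Gamma$. Note that $S\subset Z$. For $P\in Z$ choose a local equation $t_P$ of $D_i$, with $t_P=1$ if $P\notin D_i$.

\emph{A function on $\Gamma$.} Let $C$ be a component of $\Gamma$. As in Lemma \ref{recip}, the global field $\kappa(C)$ has no real places. The $\chi_t$ define an abelian extension $M/\kappa(C)$. Let $\iota$ be the id\`ele equal to $t_P$ at the places above each $P\in Z$, and to $1$ elsewhere. Then $\iota$ has trivial Artin symbol in $M$. Indeed, by (2) only points of $S$ can contribute. If $C$ meets $S$, then $C$ is a component of $\bigcap_{j\neq i}D_j$, and Lemma \ref{recip} applies.

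Choose small open groups of units at the places above $Z$, and take the full unit groups elsewhere. Their product, together with $\kappa(C)^*$ and the uniformizers at split points outside $Z$, generates an open subgroup of finite index in the id\`eles. Its class field contains $M$, and almost every place that splits completely in $M$ does so in this field. By Chebotarev's theorem the two fields coincide. So $\iota$ belongs to the subgroup.

We do this for every $C$, with unit groups small relative to $h^N$ and to the conductor of $\Gamma$. We obtain a rational function $\varphi$ on $\Gamma$ such that $\varphi/t_P\in1+h^N\mathfrak m_{\Gamma,P}$ for all $P\in Z$, and such that all zeros and poles of $\varphi$ outside $Z$ are split.

\emph{Sections on $\Gamma$.} Choose an effective divisor $\Delta$ on $\Gamma$, supported at split points outside $Z$, that bounds the poles of $\varphi$ and meets every component. After multiplying its parts by suitable integers, we may assume that it has the same degree as some power $\cL^{m_0}$, $m_0>0$, on every vertical component. The line bundles on $\Gamma$ of degree zero on all vertical components form a finite group. This follows from the finiteness of class groups of global fields and of the residue fields at the singular points.

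So for all sufficiently divisible $m$ there is a section $z$ of $\cL^m|_\Gamma$ whose divisor is a positive multiple of $\Delta$. Then $x=\varphi z$ is a section of $\cL^m(-D_i)|_\Gamma$. As sections of these bundles, $x$ and $z$ vanish only at split points outside $Z$. Moreover, $z=x+h^Ny$ for a section $y$ of $\cL^{m-N}|_\Gamma$.

\emph{Lifting to $\cX$.} For each $J\not\ni i$, consider the components of $\bigcap_{j\in J}F_j$ of dimension $d-|J|$. By (1), none of them lies in $D_i$. Those contained in $\Gamma$ are components of $\Gamma$ or points of $\Gamma\cap H$, and neither $x$ nor $z$ vanishes identically on them. On each of the others choose a closed point outside $\Gamma\cup D_i$.

For large $m$, Serre vanishing lets us lift $x$ and $y$ to $\cX$ with arbitrary values at the chosen points. We arrange that $x$ and $z=x+h^Ny$ are nonzero there. Put $f_i=x/z$. Let $E_i$ be the union of the zero sets of $z$ and of $x$, the latter taken as a section of $\cL^m(-D_i)$. Then (1) and (2) still hold, and (3) holds for $f_i$.
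\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $K$ be a finitely generated field of transcendence degree $n$ over $\QQ$, and let $\ell$ be a prime. Suppose that $K$ contains a primitive $\ell$th root of unity and is not formally real. Then for any $\alpha_1,\dots,\alpha_r\in H^{n+2}(K,\ZZ/\ell)$ there are $f_1,\dots,f_{n+1},g_1,\dots,g_r\in K^*$ such that
$$
\alpha_t=(g_t,f_1,\dots,f_{n+1})\quad\text{for all }t.
$$
In particular, every element of $H^{n+2}(K,\ZZ/\ell)$ is a symbol.
\end{theorem}

\begin{proof}
Take the functions constructed above. Fix $t$, and put $\alpha=\alpha_t$ and $\gamma=\chi_t\cup(f_1,\dots,f_d)$. By Corollary \ref{global} it suffices to show that $\alpha=\gamma$ over $K_w$ for every valuation $w$ of positive residue characteristic. Let $\xi$ be the center of $w$. Put $I=\{i:\xi\in D_i\}$ and $J=\{j\geq1:\xi\in F_j\}$, so that $I\subset J$.

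Suppose that $\xi\in H$. By Proposition \ref{slots}(1), some $j\geq 1$ lies outside $J$, so $\gamma$ dies over $K_w$ by Lemma \ref{modulus}. Also $\dim\xi<d-|I|$, so $\alpha$ dies by Lemma \ref{formula}(a).

Now suppose that $\xi\notin H$. Over $K_w$ we have $\gamma=\lambda(G_\xi)\cup f_J$, where
$$
G_\xi=\varepsilon_J\,\chi_t\cup f_{J^c}\in H^{e+1}(\kappa(\xi),\ZZ/\ell(e)),\qquad e=d-|J|.
$$
If $\dim\xi<e$, then $G_\xi$ and $A_\xi$ both vanish. So assume $\dim\xi=e$.

Let $\omega$ be a valuation of $\kappa(\xi)$ with finite residue field and center $P\notin S$. We claim that $G_\xi$ dies over $\kappa(\xi)_\omega$. If $P$ lies on $F_1,\dots,F_d$, then $P$ is split and $\chi_t$ dies. Otherwise $P\notin F_j$ for some $j\in J^c$. Then $\chi_t\cup(f_j)$ dies, by Lemma \ref{modulus} if $P\in H$ and by \ref{lift} if $P\notin H$. This proves the claim.

If $\xi$ lies on some $E_j$, then its closure misses $S$, so $G_\xi=0$ by Theorem \ref{finite}. Also $A_\xi=0$. This follows from Lemma \ref{formula}(a) if $I\neq J$, and from Lemma \ref{formula}(b) and Theorem \ref{finite} if $I=J$.

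If $\xi$ lies on no $E_j$, then $I=J$. The $f_i$ are local equations of the $D_i$, both at $\xi$ and at the points of $S$. At $P\in S$ the torsor $\chi_t$ has fiber $\psi_{t,P}$. By Lemma \ref{formula}(b) and the claim, $A_\xi$ and $G_\xi$ agree over every $\kappa(\xi)_\omega$ with finite residue field. They are therefore equal by Theorem \ref{finite}, and over $K_w$ we get
$$
\alpha=\lambda(A_\xi)\cup f_I=\gamma.
$$
\end{proof}

\begin{question}
Does Theorem \ref{main} hold with $\ZZ/\ell^s$ in place of $\ZZ/\ell$, when $K$ contains the $\ell^s$th roots of unity?
\end{question}

\section{Examples}

\begin{example}
The degree in Theorem \ref{main} cannot be lowered by one. Let $k$ be a totally imaginary number field containing $\zeta$, and let $K=k(x_1,\dots,x_n)$ with $n\geq1$. Choose $(a,b)\in H^2(k)$ that is nonzero at a finite place $v$. Choose $c\in k^*$ that is an $\ell$th power at $v$ but not in $k$. Then $(a,b)$ is not split by $k(\sqrt[\ell]c)$, so $(a,b)+(c,x_1)$ has index $\ell^2$ over $k((x_1))$ and is not a symbol. A residue of a symbol is a symbol. Hence
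$$
\bigl((a,b)+(c,x_1)\bigr)\cup(x_2,\dots,x_n)\in H^{n+1}(K)
$$
is not a symbol.
\end{example}

For odd $\ell$, a field containing $\zeta$ is never formally real. For $\ell=2$ this hypothesis is needed.

\begin{example}
Let $\ell=2$ and $K=\QQ(x,y)$. Consider the four orderings induced from $\RR((x))((y))$, and index them by the signs of $x$ and $y$ as points of $\FF_2^2$. The sign of any element of $K^*$ is an affine function on this plane. A symbol is nonzero over a real closure exactly when all its slots are negative, so it is nonzero at $0$, $1$, $2$ or $4$ of these orderings. The class
$$
(-1,-1,-1,-1)+(-1,-1,x,y)\in H^4(K,\ZZ/2)
$$
is nonzero at exactly three of them, and so is not a symbol.
\end{example}

\end{document}
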